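# The directed polymer at the critical tail exponent: sharp threshold, stable limit, and a criterion for weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berger and Lacoin found the intermediate disorder limit of the directed polymer in dimension $d\ge3$ when the disorder has tail index below $\alpha=1+2/d$. They left open the case of index $\alpha$. We show that in this case the right scale is $\beta\asymp(\log N)^{-2/\alpha}$, and that there is a transition on this scale at an explicit constant. Below the threshold we obtain an explicit stable limit law for the partition function, and above it the exponent of decay. We deduce the exact high-temperature asymptotics of the logarithm of the free energy. For an arbitrary disorder law, we prove that a weak disorder phase exists if and only if $\mathbb E[\eta_+^{\alpha}\log_+\eta]<\infty$.

## 1. Introduction

Let $S$ be simple random walk on $\mathbb Z^d$, $d\ge3$, with law $\mathbf P$. Let $(\eta_{n,x})$ be i.i.d. under $\mathbb P$, with $\eta\ge-1$ and $\mathbb E\eta=0$. For $\beta\in(0,1)$ put
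$$Z_N=\mathbf E\prod_{n=1}^N(1+\beta\eta_{n,S_n}),\qquad F(\beta)=-\lim_{N\to\infty}\frac1N\,\mathbb E\log Z_N .$$
The polymer measure has density $Z_N^{-1}\prod_{n\le N}(1+\beta\eta_{n,S_n})$ with respect to $\mathbf P$. The free energy $F$ is nondecreasing and is also the almost sure limit of $-N^{-1}\log Z_N$ [14]. Let $\beta_c$ be the threshold above which $F>0$. Weak disorder means $\lim Z_N>0$ almost surely. Throughout,
$$\theta=\frac2d,\qquad \alpha=1+\theta,\qquad \kappa=2^{\theta}\,\frac{d}{2\pi}\,\alpha^{-d/2}.$$

### Previous results

Berger and Lacoin [1, Theorems 2.1 and 2.4] treat tail index strictly below $\alpha$. With $\beta$ a suitable negative power of $N$, the partition function and the polymer measure converge to those of the continuum polymer in stable noise [2]. Gomez [8] extended this to general heavy-tailed polynomial chaos, again under a strict subcriticality condition. For tail index above $\alpha$, Viveros [14] proved weak disorder for small $\beta$.

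The remaining, critical case is
$$\mathbb P(\eta>u)\sim c_\eta u^{-\alpha}\qquad(u\to\infty),\quad c_\eta>0.\tag{T}$$
The best results I know under (T) are those of Viveros [14]: as $\beta\to0$,
$$c\exp(-C\beta^{-2\alpha})\le F(\beta)=o(\beta^k)\quad\text{for every }k .$$
Remark 2.3 of [1] asks for the correct scaling of $\beta$ and for the scaling limit at index $\alpha$. It also asks, as a "challenging open problem", for which slowly varying $\varphi$ the tail $\varphi(u)u^{-\alpha}$ gives $\beta_c>0$.

### New results

Set $c_*=\frac12\sqrt{(d+2)\kappa c_\eta}$. We consider arbitrary sequences of pairs $(\beta,N)$ with $N\to\infty$ and
$$c_*\,\beta^{\alpha/2}\log N\longrightarrow\omega\in(0,\infty).\tag{1.1}$$
Let $\mathcal S$ be the centred stable variable with
$$\log Ee^{it\mathcal S}=\psi(t):=\int_0^\infty(e^{itu}-1-itu)\,\alpha u^{-1-\alpha}\,du .$$

**Theorem 1.** Assume (T) and (1.1).

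(a) If $\omega<\pi/2$, then
$$(\log N)^{1/\alpha}(Z_N-1)\ \Longrightarrow\ \Big(\frac{4\,\omega\tan\omega}{d+2}\Big)^{1/\alpha}\mathcal S .$$
Moreover $Z_N\to1$ in $L^1$, and the law of the interpolated path $(\sqrt{d/N}\,S_{Nt})_{t\in[0,1]}$ under the polymer measure converges in probability to Wiener measure.

(b) If $\omega>\pi/2$, then $Z_N=\exp\big(-N^{1-\frac{\pi}{2\omega}+o(1)}\big)$ with probability tending to one.

**Theorem 2.** Under (T),
$$\lim_{\beta\to0}\beta^{\alpha/2}\log F(\beta)=-\frac{\pi}{\sqrt{(d+2)\kappa c_\eta}} .$$

**Theorem 3.** Make no assumption on the tail of $\eta$.

(a) If $\mathbb E[\eta_+^\alpha\log_+\eta]<\infty$, then $\sup_N\mathbb EZ_N^\alpha<\infty$ for small $\beta$. In particular, weak disorder holds for small $\beta$.

(b) If $\mathbb E[\eta_+^\alpha\log_+\eta]=\infty$, then $F(\beta)>0$ for every $\beta\in(0,1)$.

For the tail $\varphi(u)u^{-\alpha}$, Theorem 3 says that $\beta_c>0$ if and only if $\int^\infty\varphi(u)\log u\,\frac{du}u<\infty$. This solves the open problem quoted above. The behaviour exactly at $\omega=\pi/2$ is not treated here.

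### Method and credit

Two large weights $\xi,\xi'$ at time distance $n$ act like one weight of order $\xi\xi'n^{-d/2}$. On a logarithmic scale this merging rule leads to the coalescence equation of Derrida and Retaux [7]. Its exponential solutions, known from [7] (see also [9]), produce the tangent. Theorem 3 parallels the criticality condition for their recursive model [6, 10]. A logarithmic moment of the same form, for small jumps, is a sufficient condition for solving the stochastic heat equation with Lévy noise [3]. Theorem 1 is a heavy-tailed counterpart of the finite-variance result of [5] in $d=2$.

We use size-biasing as in Birkner [4] and Junk–Lacoin [11], and coarse-graining as in Lacoin [12]. The multiscale construction of Section 5 extends Viveros's idea of detecting pairs of large weights [14]. Apart from classical results, the proofs are self-contained.

## 2. Notation

Write $L=\log N$, $\xi=\beta\eta$ and $\zeta=1+\xi$. For a site $z=(n,x)$ let $p(z)=p_n(x)=\mathbf P(S_n=x)$. For a function $f$ of the first $N$ steps, put
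$$Z_N[f]=\mathbf E\Big[f(S)\prod_{m\le N}\zeta_{m,S_m}\Big],\qquad Z(z)=\mathbf E\Big[\prod_{m<n}\zeta_{m,S_m};\,S_n=x\Big].$$
Let $Z(z,z')$ be the analogue of $Z(z')$ for a walk started at $z$. It contains the weight of neither endpoint.

The local limit theorem [13] states that
$$n^{d/2}p_n(x)-2(d/2\pi)^{d/2}e^{-d|x|^2/2n}\to0$$
uniformly over $x$ with the parity of $n$. Hence $p_n\le Cn^{-d/2}$, and with $\mathcal N$ a standard Gaussian vector,
$$n\,p_n(S_n)^\theta\Longrightarrow W:=2^\theta\frac d{2\pi}e^{-|\mathcal N|^2/d},\qquad EW=\kappa.\tag{2.1}$$

The size-biased law $\tilde{\mathbb P}$ is defined as follows. Sample a simple random walk $X$, the *spine*. Give the sites $(n,X_n)$ independent weights of law $\zeta\,d\mathbb P$, denoted $\zeta_n=1+\xi_n$. Give all other sites independent weights of the original law. For $\Phi\ge0$ depending only on times up to $n$,
$$\mathbb E\,\mathbf E\Big[\Phi(S,\eta)\prod_{m\le n}\zeta_{m,S_m}\Big]=\tilde{\mathbb E}\,\Phi(X,\eta).\tag{2.2}$$
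Under $\tilde{\mathbb P}$, the symbols $\xi$ and $\zeta$ without index refer to a spine site.

We put $g=2\omega^2$, so that (1.1) reads
$$\tfrac\alpha\theta\,\kappa\, c_\eta\,\beta^\alpha L^2\to g.\tag{2.3}$$

## 3. A volume computation

A *word* of length $k\ge0$ is a vector $(b_0,a_1,b_1,\dots,a_k,b_k)$ with $a_i\ge0$ and *gaps* $b_i\in[0,1]$. For $1\le i\le j\le k$ define the *excess* and the *height*
$$e(i,j)=\sum_{l=i}^ja_l-\sum_{l=i-1}^jb_l+\max_{i-1\le l\le j}b_l,\qquad h_j=\sum_{l=1}^j(a_l-b_{l-1}),$$
with $h_0=0$. A word is *admissible* if all its excesses are nonnegative. We use three sets:

- $\mathcal R_k\subset\mathbb R^{2k+1}$ is the set of admissible words of length $k$.
- $\mathcal R_k^*\subset\mathbb R^{2k}$ is its slice $b_k=1$.
- $\mathcal P_k$ is the compact set of words in $\mathcal R_k$ with $h_1,\dots,h_k\le0$.

**Lemma 4.** Let $0<\omega<\pi/2$, $g=2\omega^2$ and $s>2\omega\tan\omega$. With respect to Lebesgue measure,
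$$\sum_{k\ge0}g^k|\mathcal P_k|=\frac{\tan\omega}\omega,\qquad \sum_{k\ge0}g^k\Big(\int_{\mathcal R_k^*}e^{-sh_k}+\int_{\mathcal R_k}e^{-sh_k}\Big)<\infty .$$

*Proof.* We make two observations.

(i) Changing a largest gap changes no excess, as long as that gap remains a largest one.

(ii) Let $b_m$ be the largest of $b_1,\dots,b_{k-1}$. If $i\le m<j$ and $(i,j)\ne(1,k)$, then $b_m\ge\min(b_{i-1},b_j)$, which gives $e(i,j)=e(i,m)+e(m+1,j)$. So a word is admissible if and only if $e(1,k)\ge0$ and both pieces $(b_0,\dots,b_m)$ and $(b_m,\dots,b_k)$ are admissible.

For $k\ge1$, $t\in[0,1]$ and $y\ge t$, consider the admissible words with $b_0=b_k=t$, all gaps at most $t$, and
$$\sum_{l=1}^ka_l-\sum_{l=1}^{k-1}b_l=y .$$
Let $\rho_k(t,y)$ be their volume in the coordinates $(a_1,b_1,\dots,a_{k-1},b_{k-1})$. Here $e(1,k)=y-t\ge0$, and $\rho_1=1$. Cutting at the largest interior gap $b$ and using (i) and (ii), we get for $k\ge2$
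$$\rho_k(t,y)=\sum_{m=1}^{k-1}\int_0^t\!\int_b^y\rho_m(b,y')\,\rho_{k-m}(b,y+b-y')\,dy'\,db.\tag{3.1}$$

Let $B(t)=2\omega\tan\omega t$ and $A(t)=g/\cos^2\omega t$, so that $B'=A$ and $A'=AB$. The function $\rho(t,y)=A(t)e^{B(t)(y-t)}$ satisfies
$$\rho(0,y)=g,\qquad\partial_t\rho(t,y)=\int_t^y\rho(t,y')\rho(t,y+t-y')\,dy'.$$
It is analytic in $g$ for $|g|<\pi^2/2$. Its Taylor coefficients therefore obey (3.1), and $\rho=\sum_{k\ge1}g^k\rho_k$.

In almost every word of $\mathcal P_k$ the largest gap is $b_0$. Indeed, if it is $b_m$ with $m\ge1$, then $0\le e(1,m)=h_m\le0$. To a word whose largest gap is $b_0$, append $a_{k+1}=b_k-h_k$ and $b_{k+1}=b_0$. The new excesses are $e(i,k+1)=-h_{i-1}$. So the extended word is admissible exactly when the original lies in $\mathcal P_k$, and it has $y=b_0$. Hence $|\mathcal P_k|=\int_0^1\rho_{k+1}(t,t)\,dt$, and
$$\sum_kg^k|\mathcal P_k|=g^{-1}\int_0^1A(t)\,dt=\frac{\tan\omega}\omega .$$

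Cut a word of $\mathcal R_k^*$ at the successive records $t_1<\dots<t_r$ of $b_0,\dots,b_{k-1}$. By (i), the piece starting at $t_i$ is one of those counted by $\rho(t_i,y_i)$ for some $y_i\ge t_i$. Also $h_k=\sum_i(y_i-t_i)$. Thus
$$\sum_kg^k\int_{\mathcal R_k^*}e^{-sh_k}\le\exp\int_0^1\frac{A(t)}{s-B(t)}\,dt<\infty .$$
Finally, cut a word of $\mathcal R_k$ at its largest gap $b_m$ and reverse the second piece. By (i) this gives elements of $\mathcal R_m^*$ and $\mathcal R_{k-m}^*$, whose final heights add up to at most $h_k+1$. So the series for $\mathcal R_k$ is at most $e^s$ times the square of the series for $\mathcal R_k^*$. ∎

## 4. Below the threshold: proof of Theorem 1(a)

Assume (T) and (1.1) with $\omega<\pi/2$. Fix $\omega_1\in(\omega,\pi/2)$ and $s>2\omega_1\tan\omega_1$, and put
$$q=\theta(1-s/L).$$
Throughout this section $N$ is large, constants do not depend on $N$, and all times lie in $[1,N]$.

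### 4.1 One-site estimates

Call a site *big* if $\xi>1/4$. To a big value $\xi$ and a time gap $m$ we attach the coordinates
$$a=\theta\log_+\xi/L,\qquad b=\log m/L .$$
Uniformly in $u\ge1/4$ we have $\mathbb P(\xi>u)\sim c_\eta\beta^\alpha u^{-\alpha}$. Integrate by parts and use (2.3). For fixed $\delta>0$, uniformly over intervals $\mathcal I\subset[0,\infty)$ of length $\delta$, we get
$$L\,\mathbb E[\xi^\alpha;\text{big},a\in\mathcal I]\to g\delta/\kappa,\qquad L\,\tilde{\mathbb E}[\xi^\theta;\text{big},a\in\mathcal I]\to g\delta/\kappa.\tag{4.1}$$
In the same way, for all $t>0$,
$$\mathbb E[\xi^{1+q};\text{big}]\le\tilde{\mathbb E}[\xi^q;\text{big}]\le C/L,\tag{4.2}$$
$$\tilde{\mathbb E}[(t\xi)\wedge1;\text{big}]\le CL^{-2}t^q,\qquad\mathbb P(t\xi\ge1,\text{big})\le CL^{-2}(t^\alpha\wedge1).\tag{4.3}$$
Since $\mathbb E\xi=0$ and $\theta\le2/3$,
$$\tilde{\mathbb E}[\xi;\xi\le\tfrac14]=\mathbb E[\xi^2;\xi\le\tfrac14]-\mathbb E[\xi;\xi>\tfrac14]\sim\alpha c_\eta\beta^\alpha4^\theta\Big(\frac1{4(1-\theta)}-\frac1\theta\Big)<0.\tag{4.4}$$

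Let $\bar p_m(x)=\max(p_m(x),L^{-1}m^{-d/2})$. By (2.1), in the sense of weak convergence,
$$\frac1L\sum_{m\le N}\tilde{\mathbb E}[\bar p_m(X_m)^\theta]\,\delta_{\log m/L}\longrightarrow\kappa\,\mathrm{Leb}_{[0,1]}.\tag{4.5}$$
On $[1,N]$ the kernel $\Gamma(m)=m^{-qd/2}$ lies between $1/m$ and $e^s/m$. Hence, on this range,
$$\sum_m\Gamma(m)\le CL,\qquad\Gamma*\Gamma\le CL\,\Gamma.\tag{4.6}$$

### 4.2 Expansion along the spine

For a set $I=\{n_1<\dots<n_k\}$ of big spine times, with $n_0=0$, define
$$\bar w_*(I)=\prod_{i=1}^k\xi_{n_i}\,\bar p_{n_i-n_{i-1}}(X_{n_i}-X_{n_{i-1}}),\qquad\bar w_n(I)=\bar w_*(I)\,\bar p_{n-n_k}(X_n-X_{n_k})\quad(n>n_k).$$
In this subsection $n$ is either a time or the symbol $*$, which stands for a free endpoint. The coordinates $a,b$ turn $(I,n)$ into a word, with $b_k=1$ when $n=*$.

Let $Y_n=\sum_I\bar w_n(I)$, the empty set included. Let $\mathcal G$ be the $\sigma$-field generated by $X$ and the variables $\xi_m\mathbf 1_{\xi_m>1/4}$. By (4.4), a spine site that is not big has conditional mean weight at most one. So the conditional mean weight of a path $S$ is at most $\prod_{m\text{ big}}(1+\xi_m\mathbf 1_{S_m=X_m})$. Expanding this product gives, for $f\ge0$,
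$$\tilde{\mathbb E}[Z(n,X_n)\mid\mathcal G]\le Y_n,\qquad\tilde{\mathbb E}[Z_N[f]\mid\mathcal G]\le\mathbf Ef+\|f\|_\infty(Y_*-1).\tag{4.7}$$

Define $v_n(I)$ like $\bar w_n(I)$, but with each $\bar p_m(\cdot)$ replaced by $m^{-d/2}$ and each $\xi$ replaced by $L^6\xi$. Call $J$ *essential* (for $n$) if $v_n(J)\ge v_n(J')$ for all $J'\subset J$. The factor $L^6$ is negligible in the coordinate $a$, but it makes the contribution of inessential points summable, as we now show.

Every $I$ contains an essential $J$ with $v_n(J)\ge v_n(I)$: take a maximiser of $v_n$ among its subsets. Put $l=|I\setminus J|$. Passing from $J$ to $I$ destroys at most $l$ gaps and creates at most $2l$. Therefore
$$\frac{\bar w_n(I)}{\bar w_n(J)}\le(CL^{-5})^l\frac{v_n(I)}{v_n(J)}\le(CL^{-5})^l\Big(\frac{v_n(I)}{v_n(J)}\Big)^q .$$
Let $D_n(J)\ge1$ be the sum of the last expression over all sets $I\supset J$ of big times. Then
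$$Y_n\le\sum_{J\text{ essential}}\bar w_n(J)D_n(J),\qquad\tilde{\mathbb E}\big[D_n(J)\mid X,(\xi_m)_{m\in J}\big]\le(1+C/L)^{|J|+1}.\tag{4.8}$$
To see the second bound, note that the sum factorises over the $|J|+1$ gaps of $J$. By (4.2) and (4.6), each inserted point costs at most $CL^{-5}\cdot L^{6q}\cdot(C/L)\cdot CL\le C'/L$, because $6q\le4$.

**Lemma 5.** There are $C$ and $\varrho<1$ such that, for all large $N$ and all $k\ge0$,
$$\tilde{\mathbb E}\sum_{\substack{J\text{ essential}\\|J|=k}}\bar w_*(J)^q\le C\varrho^k,\qquad\frac1L\sum_{n\le N}\tilde{\mathbb E}\sum_{\substack{J\text{ essential}\\|J|=k}}\bar w_n(J)^q\le C\varrho^k .$$

*Proof.* Deleting the points $i,\dots,j$ of an essential set does not increase $v_n$. If this deletion creates a merged time gap, that gap is at most $2^{j-i+1}$ times the largest of its parts. Taking logarithms,
$$e(i,j)\ge-C(j-i+1)\frac{\log L}L.\tag{4.9}$$
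This also holds when $n=*$ and $j=k$, since then $e(i,k)=h_k-h_{i-1}$.

Partition the space of words into cubes of side $\delta$, where $1/\delta$ is a fixed integer. Within a cube, $e(i,j)$ varies by at most $2\delta(j-i+1)$. So if a cube contains the word of an essential set, adding $3\delta$ to every $a_i$ moves the whole cube into $\mathcal R_k$, respectively $\mathcal R_k^*$. On the moved cube, $h_k$ exceeds its value at that word by at most $5\delta k$.

Next, $\bar w_n(J)^q\le C\bar w_n(J)^\theta e^{-sh_k+s\delta k}$. By independence, (4.1) and (4.5), the expected total of $\bar w^\theta$ over words in a cube is at most $C(ge^\delta)^k$ times its volume. (In the second case this total includes the sum over $n$ and the factor $1/L$.)

The two quantities in the lemma are thus at most $C(ge^{(6s+1)\delta})^k\int e^{-sh_k}$, the integral being over $\mathcal R_k^*$ or $\mathcal R_k$. Choose $\delta$ with $ge^{(6s+1)\delta}<2\omega_1^2$ and apply Lemma 4 with $\omega_1$. ∎

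### 4.3 Concentration

**Lemma 6.** We have
$$\sup_{0\le f\le1}\mathbb E\big|Z_N[f]-\mathbf Ef\big|\to0,\qquad\sum_zp(z)^\theta\,\mathbb E|Z(z)-p(z)|=o(L).$$

*Proof.* Let $\Delta_n=(Y_n/\bar w_n(\emptyset)-1)\wedge1$. By (4.8),
$$\Delta_n\le D_n(\emptyset)-1+\sum_{J\ne\emptyset\text{ essential}}D_n(J)\Big(\frac{\bar w_n(J)}{\bar w_n(\emptyset)}\wedge1\Big).$$
We claim that
$$\tilde{\mathbb E}\Delta_*\to0,\qquad\frac1L\sum_{n\le N}\tilde{\mathbb E}[\bar p_n(X_n)^q\Delta_n]\to0.\tag{4.10}$$
In both expressions, $D_n(\emptyset)-1$ contributes $O(1/L)$. Since $t\wedge1\le t^q$, Lemma 5 bounds the contribution of $|J|=k$ by $C\varrho^k(1+C/L)^{k+1}$. For fixed $k\ge1$ this contribution is also $O(1/L)$: drop the condition that $J$ is essential, integrate one $\xi$ by (4.3) and the others by (4.2), and sum over the gaps by (4.6). Dominated convergence proves (4.10).

Let $\phi(t)=(t-1)/(t+1)$. This function is increasing and concave on $[0,\infty)$, and $\phi(t)\le(t-1)_+\wedge1$. If $Q\ge0$ has mean one, Cauchy–Schwarz gives
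$$(\mathbb E|Q-1|)^2\le2\,\mathbb E\frac{(Q-1)^2}{Q+1}=4\,\mathbb E[Q\phi(Q)].$$

Take $Q=Z_N[f]/\mathbf Ef$ with $1\le f\le2$. By (2.2), conditional Jensen and (4.7), we have $\mathbb E[Q\phi(Q)]\le4\tilde{\mathbb E}\Delta_*$. The first assertion follows by linearity in $f$.

Now take $Q=Z(z)/p(z)$, where $z=(n,x)$ satisfies $p(z)=\bar p(z)$. In the same way, $\mathbb E[Q\phi(Q)]\le\tilde{\mathbb E}[\Delta_n\mid X_n=x]$. By (4.10), the sum of $p(z)^\alpha(\mathbb E|Q-1|)^2$ over these sites is $o(L)$. The remaining sites have total $p^\alpha$-mass $O(L^{1-\theta})$. Since $\sum_zp(z)^\alpha=O(L)$, Cauchy–Schwarz gives the second assertion. ∎

Lemma 6 and Donsker's theorem give the $L^1$ convergence and the Wiener limit in Theorem 1(a).

### 4.4 A law of large numbers

**Proposition 7.** In probability,
$$V_N:=\frac1L\sum_zZ(z)^\alpha\longrightarrow V:=\kappa\,\frac{\tan\omega}\omega .$$

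*Proof.* A *chain* is a sequence $J=(z_1,\dots,z_k)$ of big sites with increasing times. With $z_0=0$, put
$$w(J)=\prod_{i=1}^k\xi_{z_i}\,p(z_i-z_{i-1}),\qquad w_z(J)=w(J)\,p(z-z_k).$$

**Step 1: upper bound.** Fix $K$. Let $\Omega_K$ be the event that $\max_{n\le N}Z_n\le L$ and that $w(J)<1$ for all chains with $1\le|J|\le K$. By (4.2), (4.3) and (4.6), the expected number of chains of length $k$ with $w(J)\ge1$ is at most
$$CL^{-2}(C/L)^{k-1}(CL)^k=O(1/L).$$
Together with Doob's inequality, this gives $\mathbb P(\Omega_K)\to1$.

On $\Omega_K$ every $Z(z)$ is at most $L$. Let $\Omega'_n\in\mathcal G$ be the event that $w(J)<1$ for all chains on the spine before time $n$ with $1\le|J|\le K$. The map $t\mapsto(t\wedge L)^\theta$ is increasing, concave and subadditive. So (2.2), (4.7) and (4.8) give
$$\mathbb E[V_N;\Omega_K]\le\frac1L\sum_{n\le N}\tilde{\mathbb E}\Big[\mathbf 1_{\Omega_n'}\sum_{J\text{ essential}}(\bar w_n(J)\wedge L)^\theta D_n(J)\Big].$$
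Since $(t\wedge L)^\theta\le2t^q$, Lemma 5 shows that the terms with $|J|>K$ contribute at most $C\varrho^K+o(1)$.

For $|J|=k\le K$, keep from $\Omega'_n$ only the constraints on the initial segments of $J$, and integrate $D_n(J)$ by (4.8). The terms in which some factor $\bar p$ differs from $p$ contribute $O(L^{-q})$, by (4.2) and (4.6). In the other terms the constraints give $h_i\le o(1)$ for all $i$, while (4.9) gives $e(i,j)\ge-o(1)$. The corresponding compact sets of words shrink to $\mathcal P_k$. By (4.1) and (4.5), these terms contribute at most $\kappa g^k|\mathcal P_k|+o(1)$. Lemma 4 now gives
$$\limsup\mathbb E[V_N;\Omega_K]\le V+C\varrho^K.\tag{4.11}$$

**Step 2: an explicit sum.** Fix $K$ and $\Lambda$. For $0\le k\le K$, fix a finite union $\mathcal B_k\subset\mathcal P_k$ of closed boxes on which all the defining inequalities are strict, including $0<b_i<1$. Constants in Steps 2 and 3 may depend on these choices.

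Let $\mathcal J$ be the random set of pairs $(J,z)$ such that:

- $J$ is a chain of length $k\le K$, and $z$ is a later site;
- each of the $k+1$ increments $(m,y)$ of $(0,J,z)$ satisfies $p_m(y)>0$ and $|y|\le\Lambda\sqrt m$;
- the word of $(J,z)$ lies in $\mathcal B_k$.

Put $U=L^{-1}\sum_{\mathcal J}w_z(J)^\alpha$. By (4.1) and (2.1),
$$\mathbb EU\to\sum_{k\le K}\kappa_\Lambda^{k+1}(g/\kappa)^k|\mathcal B_k|,\qquad\kappa_\Lambda=E[W;|\mathcal N|\le\Lambda\sqrt d].$$
By Lemma 4, this limit can be made arbitrarily close to $V$.

Let $(J,z)\in\mathcal J$. By the local limit theorem, any two points $z',z''$ of $(0,J,z)$ at time distance $m>0$ satisfy $p(z''-z')\asymp m^{-d/2}$. Hence deleting the points $i,\dots,j$ lowers $\frac\theta L\log w_z$ by $e(i,j)+O(1/L)$. Likewise, the first $i$ points of $J$ have $\frac\theta L\log w=h_i+O(1/L)$. By strictness there is $c>0$ with
$$w_z(I)\le N^{-c}w_z(J)\quad(I\subsetneq J),\qquad w(I)\le N^{-c}\quad(\emptyset\ne I\subset J).\tag{4.12}$$

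All values $\xi$ occurring in $\mathcal J$ lie in $[1,N^C]$, and
$$\mathbb E[\xi^\alpha;1\le\xi\le N^C]\le C'/L.\tag{4.13}$$
Use $p_m^\alpha\le Cp_m/m$ and the Chapman–Kolmogorov equation. For $z',z''$ as above and $1\le l\le K$, summing over intermediate sites gives
$$\sum_{y_1,\dots,y_l}\big(p(y_1-z')\,p(y_2-y_1)\cdots p(z''-y_l)\big)^\alpha\le\frac{CL^l}m\,p(z''-z')\le C'L^l\,p(z''-z')^\alpha.\tag{4.14}$$

We now bound the variance of $U$. Terms with disjoint chains are independent. Fix $(J,z)\in\mathcal J$, the values of $\xi$ on $J$, and a nonempty $I\subset J$. Consider the sum of $w_{z'}(J')^\alpha$ over $(J',z')\in\mathcal J$ with $J'\cap J=I$. By (4.13), (4.14) and $\sum_zp(z)^\alpha\le CL$, each point of $J'\setminus I$ costs a bounded factor in its conditional mean, and the endpoint $z'$ costs $CL$. So this conditional mean is at most $CL\,w(I)^\alpha$. By (4.12),
$$\operatorname{Var}U\le CN^{-c}\,\mathbb EU\to0 .$$

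**Step 3: comparison with $V_N$.** Fix $\varepsilon\in(0,1)$. Call $(J,z)\in\mathcal J$ *spoiled* if at least one of the following holds:

1. $Z(z',z'')<(1-\varepsilon)p(z''-z')$ for two consecutive points $z',z''$ of $(0,J,z)$;
2. there is $(J',z)\in\mathcal J$ with $J'\ne J$ and $w_z(J')\ge w_z(J)$.

For each $z$ at most one pair is unspoiled. For that pair, the paths through $J$ give $Z(z)\ge(1-\varepsilon)^{K+1}w_z(J)$. So if $U'$ denotes the part of $U$ coming from spoiled pairs,
$$V_N\ge(1-\varepsilon)^{\alpha(K+1)}(U-U').$$

We show that $\mathbb EU'\to0$. The partition functions in case 1 are independent of the values of $\xi$ on $J$. By Lemma 6 and (4.13), chains of length $k$ in this case contribute at most $L^{-1}(C/L)^k(CL)^k\,o(L)=o(1)$.

In case 2, let $I=J\cap J'$. By (4.12), $J'\ne I$ and $w_z(J')\ge w_z(I)$. So in some gap $(z',z'')$ of $(0,I,z)$, inserting $l\in[1,K]$ sites outside $J$, with values in $[1,N^C]$, does not lower the weight. Condition on the values on $J$. By (4.3), (4.13) and (4.14), such an insertion exists with probability at most
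$$\sum_{l=1}^KCL^{-2}(C/L)^{l-1}CL^l=O(1/L).$$
Hence $\mathbb EU'\to0$.

Steps 2 and 3 show that $\mathbb E(V-V_N)_+\to0$. With (4.11), this gives $\limsup\mathbb E[|V_N-V|;\Omega_K]\le C\varrho^K$. Since $K$ is arbitrary and $\mathbb P(\Omega_K)\to1$, the proposition follows. ∎

### 4.5 The stable limit

We use the standard conditioning argument for martingales. We have
$$L^{1/\alpha}(Z_N-1)=\sum_zc_z\eta_z,\qquad c_z=\beta L^{1/\alpha}Z(z)\ge0,$$
and $c_z$ depends only on earlier times. Since $\beta L^{1/\alpha}\to0$, Doob's inequality gives $\max_zc_z\to0$ in probability. By Proposition 7 and (1.1),
$$c_\eta\sum_zc_z^\alpha=c_\eta\beta^\alpha L^2V_N\longrightarrow\sigma:=\frac{4\omega\tan\omega}{d+2}\quad\text{in probability.}$$

By (T), the characteristic function $\chi$ of $\eta$ satisfies $\log\chi(t)\sim c_\eta\psi(t)$ as $t\to0$. Also $\psi(ct)=c^\alpha\psi(t)$ for $c\ge0$. Fix $t$, and let $\Pi_n$ be the product of $\chi(tc_z)$ over sites with time at most $n$. Then $\Pi_n$ is predictable, $|\Pi_n|$ is nonincreasing, and $\Pi_N\to\Pi:=e^{\sigma\psi(t)}\ne0$ in probability.

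Stop the process $\exp(itL^{1/\alpha}(Z_n-1))/\Pi_n$ just before $|\Pi_n|$ drops below $|\Pi|/2$. This gives a uniformly bounded martingale of mean one, which is not stopped before time $N$ with probability tending to one. Hence $\mathbb E\exp(itL^{1/\alpha}(Z_N-1))\to\Pi$. This completes the proof of Theorem 1(a). ∎

## 5. Above the threshold

### 5.1 Selectors

This subsection does not use (T).

A *pattern* is a nonempty finite set of sites with distinct positive times, taken modulo spatial translation, with a weight attached to each site. Let $\mathfrak m$ be the measure on patterns given by counting measure on the shapes and independent $\mathbb P$-distributed weights $\zeta$.

A *selector* of duration $T$ is a measurable rule that reads the first $T$ steps and weights of the spine. It either fails, or chooses a nonempty set of times in $[1,T]$ and outputs the corresponding pattern on the spine.

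Under $\tilde{\mathbb P}$, the output has a sub-probability density $u$ with respect to $\mathfrak m$. This density is at most the product of the weights in the pattern. The *score* is $M=u(\text{output})^\theta$, with $M=0$ on failure.

**Lemma 8.** There is $K_0=K_0(d)$ with the following property. Suppose a selector of duration $T$ satisfies
$$y\,\tilde{\mathbb P}(M\ge y)\ge K_0T\tag{5.1}$$
for some $y>0$. Then $\mathbb E\sqrt{Z_m}\le e^{1-m/y}$ for all $m$, and $F(\beta)\ge2/y$.

*Proof.* Let $\gamma=\tilde{\mathbb P}(M\ge y)$ and $\mathcal A=\{u\ge y^{d/2}\}$, so that $\mathfrak m(\mathcal A)\le\gamma y^{-d/2}$. For a large constant $\ell$ put
$$n=T\lceil\ell/\gamma\rceil\le2\ell y/K_0 .$$
Given $o\in\mathbb R^d$, let $E$ be the following event. For some $0\le j<n/T$, a pattern of $\mathcal A$ shifted by $jT$ in time occurs in the environment, with its first site within sup-distance $\ell\sqrt n$ of $o$. A union bound gives
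$$\mathbb P(E)\le\frac{2\ell}\gamma(3\ell\sqrt n)^d\,\gamma y^{-d/2}\le2\ell(3\ell)^d(2\ell/K_0)^{d/2}.$$
Suppose the spine starts within sup-distance $\sqrt n$ of $o$. Running the selector in the $n/T$ independent windows shows that
$$\tilde{\mathbb P}(E^c)\le e^{-\ell}+\mathbf P\Big(\max_{m\le n}|S_m|_\infty>(\ell-1)\sqrt n\Big).$$
Given $\varepsilon>0$, choose $\ell$ and then $K_0\ge2\ell$ so that both bounds are at most $\varepsilon$. Then $n\le y$.

For $\mathbf x=(x_1,\dots,x_k)\in(\mathbb Z^d)^k$ and $x_0=0$, let $Z_{\mathbf x}$ be the part of $Z_{kn}$ coming from paths with $S_{in}\in\sqrt n(x_i+[0,1)^d)$ for all $i$. Let $E_i$ be the event $E$ shifted in time by $(i-1)n$, with $o=\sqrt n\,x_{i-1}$. Let $f_i=\varepsilon$ on $E_i$ and $f_i=1$ otherwise. The $f_i$ are independent, so $\mathbb E\prod_if_i^{-1}\le2^k$. By (2.2) and the Markov property,
$$\mathbb E\Big[Z_{\mathbf x}\prod_if_i\Big]\le\prod_i\min\big(2\varepsilon,Ce^{-c|x_i-x_{i-1}|^2}\big).$$
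Cauchy–Schwarz now gives, for $\varepsilon=\varepsilon(d)$ small enough,
$$\mathbb E\sqrt{Z_{kn}}\le\sum_{\mathbf x}\mathbb E\sqrt{Z_{\mathbf x}}\le\Big(\sum_{x\in\mathbb Z^d}\sqrt{2\min(2\varepsilon,Ce^{-c|x|^2})}\Big)^k\le e^{-k}.$$
The first claim follows because $\sqrt{Z_m}$ is a supermartingale. The second follows by Jensen's inequality. ∎

### 5.2 Renormalisation

**Proposition 9.** Assume (T) and (1.1) with $\omega>\pi/2$. For large $N$, some selector satisfies (5.1) with some $y\le N$.

*Proof.* Suppose the contrary along a subsequence. Then
$$\tilde{\mathbb P}(M\ge y)\le K_0T/y\quad\text{for every selector of duration }T\text{ and every }y\le N.\tag{5.2}$$
Let $R=\lceil\exp L^{1/4}\rceil$ and $r=\log R$. Say that $\mathcal H(T,A,B,H)$ holds if some selector of duration $T$ satisfies
$$\tilde{\mathbb P}(M\ge Te^x)\ge Ae^{-(1-B)x}\qquad\text{for }2r\le x\le H.\tag{5.3}$$

**Claim.** Fix $\kappa'\in(0,\kappa)$ and let $N$ be large. Suppose that $R^2T\le N$, $L^{-3}\le A\le L^{-3/2}$, $0\le B\le L^{-1/2}$ and $H\le3L$. Then $\mathcal H(T,A,B,H)$ implies
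$$\mathcal H\big(RT,\ Ae^{rB-Cr^2A},\ B+\kappa'rA,\ H-2r\big).$$

*Proof of the claim.* Run the given selector in $R$ consecutive windows of length $T$. Call a window *active* if its score is at least $R^2T$. If exactly one or exactly two windows are active, the new selector outputs all the points selected in them. Otherwise it fails. Its output determines the active windows and their outputs.

Let $M'$ be the new score, and let $2r\le x\le H-2r$. By (5.2), any given collection of windows is entirely inactive with probability at least $\nu:=1-K_0/R$.

*One active window.* The density is multiplied by the probability that the other windows are inactive, so $M'\ge\nu M$. By (5.3), this case contributes to $\tilde{\mathbb P}(M'\ge RTe^x)$ at least
$$R\nu\cdot\nu Ae^{-(1-B)(x+r)}=\nu^2e^{rB}Ae^{-(1-B)x}.\tag{5.4}$$

*Two active windows.* Let the outputs be $J_1,J_2$, with scores $Te^{x_1},Te^{x_2}$. We only count pairs of windows whose indices differ by $j\ge L^3$. Let $D$ be the displacement of the spine from the last point of $J_1$ to the first point of $J_2$, and let $m\sim jT$ be the elapsed time. The new density is $u(J_1)u(J_2)\mu(D)$, where
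$$\mu(\cdot)=\tilde{\mathbb P}(D=\cdot\,,\text{ all other windows inactive}\mid J_1,J_2).$$

Call an output *tame* if, given that output, the spine moves farther than $L\sqrt T$ within its window with probability at most $1/L$. By Markov's inequality, outputs that are not tame have total probability at most $CLe^{-cL^2}$. So (5.3) still holds when restricted to tame outputs, with $A$ replaced by $(1-o(1))A$.

Condition on tame $J_1,J_2$. Then $D$ is the sum of a $(j-1)T$-step walk and an independent remainder. With probability $1-o(1)$ the remainder is $O(L\sqrt T)=o(\sqrt m)$. By the local limit theorem, and since $\nu\to1$, we get $\|\mu-p_m\|_1\to0$ uniformly. By (2.1), the law of $jT\mu(D)^\theta$ under $\mu$ therefore converges uniformly to that of $W$.

Consequently there is a fixed variable $W'\ge0$, with finitely many values and $EW'>\kappa'$, such that for large $N$
$$\mu\big(jT\mu(D)^\theta\ge w\big)\ge P(W'\ge w)\qquad\text{for all }w>0 .$$
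For instance, round $W$ down to a fine grid and set it to zero with a small extra probability.

Let $w>0$ be a value of $W'$, and put $h=x+r+\log(j/w)$. Then $x+r\le h\le H+2r$. If $jT\mu(D)^\theta\ge w$ and $x_1+x_2\ge h$, then $M'\ge RTe^x$. By (5.3), independence and stochastic domination, the probability that both outputs are tame and active with $x_1+x_2\ge h$ is at least
$$(1-o(1))\int_{2r\le t\le h-2r}A(1-B)e^{-(1-B)t}\,Ae^{-(1-B)(h-t)}\,dt\ \ge\ (1-o(1))\,A^2(x-3r)_+\,e^{-(1-B)x}\,\frac w{Rj}.$$
Average over $W'$ and sum over pairs of windows, using $\sum_{L^3\le j<R}(R-j)/(Rj)\sim r$. Together with (5.4), this gives for some fixed $\kappa''>\kappa'$
$$\tilde{\mathbb P}(M'\ge RTe^x)\ge Ae^{-(1-B)x}\big[\nu^2e^{rB}+\kappa''rA(x-3r)_+\big].$$
Here $rB$ and $rAx$ tend to zero uniformly, and $1/R\le r^2A$. So the bracket is at least $\exp(rB+\kappa'rAx-Cr^2A)$. This proves the claim.

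**Initialisation.** The selector of duration one that always chooses time $1$ has $M=\zeta^\theta$. By (T) and (2.3), uniformly in $x\ge2r$,
$$\tilde{\mathbb P}(M\ge e^x)=\mathbb E[\zeta;\zeta\ge e^{x/\theta}]\sim\frac{2\omega^2}{\kappa L^2}\,e^{-x}.$$
Choose $\omega'\in(\pi/2,\omega)$ and $\kappa'<\kappa$ with $\omega'^2/\kappa'<\omega^2/\kappa$. Define
$$\hat B_0=0,\qquad\hat A_j=\frac{2\omega'^2}{L^2}+\frac{\hat B_j^2}2,\qquad\hat B_{j+1}=\hat B_j+r\hat A_j,$$
and put $A_j=\hat A_j/\kappa'$ and $B_j=\hat B_j+L^{-3/2}$. Then $\mathcal H(1,A_0,B_0,3L)$ holds.

**Iteration.** Let $j^*$ be the first index with $\hat B_j\ge L^{-0.9}$. For $j<j^*$ we have $\hat A_j\le L^{-1.8}$, so $r\hat A_j=o(L^{-3/2})$. Therefore
$$A_{j+1}/A_j=1+r(\hat B_j+r\hat A_j/2)\le\exp(rB_j-Cr^2A_j).$$
This ratio tends to one uniformly. Hence
$$j^*r=\sum_{j<j^*}\frac{\hat B_{j+1}-\hat B_j}{\hat A_j}\le(1+o(1))\int_0^\infty\frac{dt}{2\omega'^2L^{-2}+t^2/2}=(1+o(1))\frac{\pi L}{2\omega'}.$$
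Thus $T:=R^{j^*}\le N^{1-c}$ for some $c>0$. The claim applies at every step and yields $\mathcal H(T,A_{j^*},B_{j^*},L)$.

Take $x=L^{0.95}$ and $y=Te^x\le N$. Then
$$y\,\tilde{\mathbb P}(M\ge y)/T\ge A_0\exp(L^{0.05})\to\infty,$$
which contradicts (5.2). ∎

## 6. Proofs of Theorem 2 and Theorem 1(b)

Let $\Phi_N(\beta)=-\mathbb E\log Z_N$. By Jensen's inequality, $\Phi_N$ is nondecreasing and subadditive in $N$. In particular $F\le\Phi_N/N$.

**Lemma 10.** Under (T) and (1.1) with $\omega<\pi/2$, the quantity $\Phi_N(\beta)$ stays bounded.

*Proof.* For a site $z$, write $Z_N=Z^z(1+\xi_z\mu_z)$. Here $Z^z$ is the partition function with $\xi_z$ set to zero, and $\mu_z\in[0,1]$ does not depend on $\xi_z$. Use the Efron–Stein inequality, the bound $\log^2(1+t)\le t^2/(1+t)$ for $t>-1$, and $\mathbb E[\xi_z\mu_z]=0$. They give
$$\operatorname{Var}\log Z_N\le\sum_z\mathbb E\frac{(\xi_z\mu_z)^2}{1+\xi_z\mu_z}=-\sum_z\mathbb E\frac{\xi_z\mu_z}{1+\xi_z\mu_z}=\beta\,\Phi_N'(\beta).$$

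Choose $\lambda>1$ with $\lambda^{\alpha/2}\omega<\pi/2$. Theorem 1(a) holds along arbitrary sequences. So for large $N$ we have $\mathbb P(\log Z_N\ge-1)\ge1/2$ at every parameter $b\in[\beta,\lambda\beta]$. On this interval, therefore,
$$b\,\Phi_N'(b)\ge\tfrac12(\Phi_N(b)-1)_+^2 .$$
If $\Phi_N(\beta)>1$, integrating the derivative of $1/(\Phi_N-1)$ gives $\Phi_N(\beta)\le1+2/\log\lambda$. ∎

*Proof of Theorem 2.* Take $N=\lfloor\exp(\omega c_*^{-1}\beta^{-\alpha/2})\rfloor$. If $\omega<\pi/2$, Lemma 10 gives $F(\beta)\le C/N$. If $\omega>\pi/2$, Proposition 9 and Lemma 8 give $F(\beta)\ge2/N$. Letting $\omega\to\pi/2$ from both sides, we get $\beta^{\alpha/2}\log F(\beta)\to-\pi/(2c_*)$. ∎

*Proof of Theorem 1(b).* Let $0<\gamma_-<\pi/(2\omega)<\gamma_+<1$. The pairs $(\beta,\lfloor N^{\gamma_\pm}\rfloor)$ satisfy (1.1) with parameter $\gamma_\pm\omega$. Proposition 9 and Lemma 8 give
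$$\mathbb E\sqrt{Z_N}\le\exp(1-N^{1-\gamma_+}).$$
Lemma 10 and subadditivity give $\Phi_N\le CN^{1-\gamma_-}$. Since $\mathbb E\log_+Z_N\le1$, it follows that $\mathbb E\log_+(1/Z_N)\le C'N^{1-\gamma_-}$. Apply Markov's inequality to both bounds and let $\gamma_\pm\to\pi/(2\omega)$. ∎

## 7. Proof of Theorem 3

### 7.1 Sufficiency

Fix $C_0\ge1$ with $p_m\le C_0m^{-d/2}$. Give a spine time class $0$ if $\eta\le e$ there, and class $j\ge1$ if $2^{j-1}<\log\eta\le2^j$. Put $q_j=\theta(1+2^{-j-1})\le1$. For $j\ge-1$ define
$$Y_j(n)=\sum\ \prod_{i=1}^k(\xi_{n_i})_+\prod_{i=1}^{k+1}C_0(n_i-n_{i-1})^{-d/2}.$$
The sum is over $k\ge0$ and $0=n_0<n_1<\dots<n_{k+1}=n$, with $n_1,\dots,n_k$ of class at most $j$. Define $Y_j(*)$ in the same way, with no endpoint and no last kernel.

The variables $n^{d/2}Y_j(n)$ and $Y_j(*)$ are all at least one. For $j\ge0$, let $H_j$ be the supremum of their $q_j$-th moments under $\tilde{\mathbb P}$. Put $H_{-1}=C_0$.

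The kernel $\Gamma_j(m)=m^{-q_jd/2}=m^{-1-2^{-j-1}}$ satisfies $\sum_m\Gamma_j(m)\le C2^j$ and $\Gamma_j*\Gamma_j\le C2^j\Gamma_j$. Decompose $Y_j$ according to the points of class exactly $j$ that are used. The intervals between them carry independent copies of $Y_{j-1}$. Since $t\mapsto t^{q_j}$ is subadditive and $q_j$ decreases with $j$,
$$H_j\le\sum_{k\ge0}H_{j-1}^{k+1}(C2^jm_j)^k,\qquad m_j=\tilde{\mathbb E}[\xi_+^{q_j};\text{class }j].$$
That is, $1/H_j\ge1/H_{j-1}-C2^jm_j$ as long as the right side is positive.

Now $m_j\le e\,\beta^\theta\,\mathbb E[(1+\eta_+)^\alpha;\text{class }j]$. Hence
$$\sum_j2^jm_j\le C\beta^\theta\,\mathbb E[(1+\eta_+)^\alpha\log(e+\eta_+)].$$
If this moment is finite and $\beta$ is small, then $H_j\le2C_0$ for all $j$.

Given the spine and its weights, the mean of $Z_N$ is at most $\lim_jY_j(*)$. By (2.2) and Jensen's inequality,
$$\mathbb EZ_N^\alpha=\tilde{\mathbb E}Z_N^\theta\le2C_0 .$$
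The martingale $Z_N$ is thus uniformly integrable. By the zero–one law its limit is almost surely positive. ∎

### 7.2 Necessity

Suppose $F(\beta)=0$ for some $\beta\in(0,1)$. We prove that $\mathbb E[\zeta^\alpha\log_+\zeta]<\infty$. By Lemma 8,
$$\tilde{\mathbb P}(M\ge y)\le K_0T/y\quad\text{for every selector of duration }T\text{ and every }y>0.\tag{7.1}$$

We use *rooted* selectors. They differ from selectors in two ways. Positions are recorded relative to the starting point of the spine. The empty pattern is allowed as an output distinct from failure, and has $\mathfrak m$-mass one.

The *value* of a selector, rooted or not, is $\int u^\alpha d\mathfrak m=\tilde{\mathbb E}M$. When a pattern is assembled from several outputs, or when the root is forgotten, its density is the sum of the densities of all ways of producing it. Since $t\mapsto t^\alpha$ is superadditive, this summation can only increase the value.

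Now give a weight class $j$ if $8^j<\theta\log\zeta\le8^{j+1}$. Put
$$\gamma_j=\tilde{\mathbb P}(\text{class }j),\qquad t_j=\lfloor e^{8^j/2}\rfloor,\qquad x_j=8^j\,\mathbb E[\zeta^\alpha;\text{class }j].$$
We must show that $\sum_jx_j<\infty$. Applied to the one-site selector, (7.1) gives $\gamma_j\le K_0e^{-8^j}$. So for large $j_0$ the numbers $\nu_j=(1-\gamma_j)^{\alpha t_j}$ satisfy $\prod_{j\ge j_0}\nu_j\ge1/2$.

For $j\ge j_0$ we construct a rooted selector $\sigma_j$ of duration $T_j\le t_j^{1/4}$ that selects only weights of class below $j$. Call its value $H_j$. The selector $\sigma_{j_0}$ has duration one and always outputs the empty pattern, so $H_{j_0}=1$.

**Links.** Given $\sigma_j$, let $\tau$ be the first spine time after $T_j$ with class $j$. The *link* is the rooted selector that runs $\sigma_j$ and adds the time $\tau$. It fails if $\sigma_j$ fails or if $\tau\notin(T_j^2,t_j]$. At the pattern consisting of $J$ followed by the site $(n,x)$ with a class-$j$ weight $\zeta$, its density is
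$$u(J)\,(1-\gamma_j)^{n-T_j-1}\,\tilde{\mathbb P}(X_n=x\mid J)\,\zeta .$$
Since $n>T_j^2$, we have $\tilde{\mathbb P}(|X_n|\le3\sqrt n\mid J)\ge3/4$. Hölder's inequality gives $\sum_x\tilde{\mathbb P}(X_n=x\mid J)^\alpha\ge c/n$. Summing over $n$, the value $\lambda_j$ of the link satisfies
$$\lambda_j\ge c\,x_jH_j,\tag{7.2}$$
with $c>0$ independent of $j$.

We claim that $\lambda_j\le1$. Run $k$ links in succession, each starting at the last point selected by the previous one, and forget the root. By the strong Markov property, this selector of duration $kt_j$ has value at least $\lambda_j^k$. Its selected weights are bounded, so $M\le e^{C_jk}$. By (7.1),
$$\lambda_j^k\le\tilde{\mathbb E}M\le1+K_0kt_j\cdot C_jk .$$
Letting $k\to\infty$ proves the claim.

**Recursion.** Define $\sigma_{j+1}$ as follows. If $\tau>t_j$, it returns the result of $\sigma_j$. Otherwise it runs the link followed by a fresh copy of $\sigma_j$, and fails if either fails. Its duration is $t_j+T_j\le t_{j+1}^{1/4}$, and its value satisfies
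$$H_{j+1}\ge(\nu_j+\lambda_j)H_j .$$
Put $G_j=H_j/\prod_{j_0\le i<j}\nu_i$. Then $G_j\le2H_j$ and $G_{j+1}\ge(1+\lambda_j)G_j$. Using $\lambda_j\le1$ and (7.2),
$$\frac1{G_j}-\frac1{G_{j+1}}\ge\frac{\lambda_j}{2G_j}\ge\frac c4\,x_j .$$
The left sides sum to at most one. Hence $\sum_jx_j<\infty$, which proves Theorem 3(b). ∎
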